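\documentclass[11pt]{article}
\usepackage[hidelinks]{hyperref}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{define}[thm]{Definition}

\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\div{{\rm div}\,}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\newcommand{\av}[1]{\big\langle\!\big\langle #1\big\rangle\!\big\rangle}

\title{Inviscid limit for the Navier--Stokes equations with\\ no-slip boundary and Kraichnan noise along the wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Navier--Stokes equations with viscosity $\nu$ and no-slip condition in a smooth bounded domain of dimension two or three. They are perturbed by an energy conserving transport noise of Kraichnan type, which is parallel to the wall and has regularity $\alpha<1/2$ in the normal direction. If the amplitude $\eps\le1$ of the noise satisfies $\eps^2\nu^{2\alpha-1}\to\infty$, for instance if it is fixed, we prove that the wall friction of all Leray solutions vanishes as $\nu\to0$. If also $\eps\to0$, the solutions converge in the energy norm to the smooth solution of the deterministic Euler equations, as long as the latter exists. No criterion of Kato type, analyticity or symmetry is assumed.
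\end{abstract}

\section{Introduction}\label{sec-intro}

Let $D\subset\R^d$, $d\in\{2,3\}$, be a bounded domain with smooth boundary. This paper concerns the limit $\nu\to0$ in the stochastic Navier--Stokes equations
\begin{equation}\label{SNS}
\left\{\aligned
&\d u+u\cdot\nabla u\,\d t+\eps\circ\d W\cdot\nabla u+\nabla\d p=\nu\Delta u\,\d t,\\
&\div u=0,\qquad u|_{\partial D}=0,
\endaligned\right.
\end{equation}
where $\eps\in[0,1]$ and $W(t,x)=\sum_i\sigma_i(x)B^i_t$, the $B^i$ being independent Brownian motions. The Stratonovich term does no work, so the energy balance of \eqref{SNS} is the same as for $\eps=0$.

To describe the noise, fix a small $z_0\in(0,1)$. Let $\rho\in C^\infty(\R^d)$ be equal to the signed distance from $\partial D$ (positive in $D$) at points within distance $z_0$ of $\partial D$. Elsewhere we require that $\rho$ has the same sign as the signed distance and that $|\rho|>z_0$. Enumerate the matrices $e_a\otimes e_b-e_b\otimes e_a$, $a<b$, as $J_j$, and put
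$$n=\nabla\rho,\qquad \tau_j=J_j\nabla\rho .$$
For $d=2$ there is only the field $\tau_1=\nabla^\perp\rho$. Given $\alpha\in(0,1/2)$ and a cut-off $\chi\in C_c^\infty([0,z_0))$ equal to $1$ near $0$, we take
\begin{equation}\label{noise}
\sigma_i=a_k(\rho)\,\tau_j,\qquad a_k(z)=k^{-\frac12-\alpha}\chi(z)\sin(kz),\qquad i=(k,j),\ k\ge1 .
\end{equation}
Thus $W$ is a divergence free random shear which vanishes on the wall. In the normal variable it has the power law spectrum of Kraichnan's model \cite{Kra}. It does not depend on $\nu$ or on the solution, and it can be confined to an arbitrarily thin neighbourhood of $\partial D$. We will show that such a noise, however weak, prevents the separation of the boundary layer.

\subsection{Motivations}

A main goal of the theory of regularization by noise is to find out whether random transport can settle questions that are open for the deterministic fluid equations. Coghi and Maurelli \cite{CM} proved that Kraichnan noise gives pathwise uniqueness for the 2D Euler equations with unbounded vorticity. Jiao and Luo \cite{JL}, whose work is our starting point, treated the mSQG equations with $L^p$ data and noise of regularity $\alpha<1/2$; see Bagnara, Galeati and Maurelli \cite{BGM} for an independent result. In these proofs the noise conserves the $L^2$ norm of the active scalar, but It\^o's formula for a weaker norm contains a coercive term which dominates the nonlinearity. The theory has since been extended to all $\alpha\in(0,1)$ \cite{BG}, to anomalous dissipation \cite{GLP} and to the torus \cite{LT}. For the 3D Navier--Stokes equations, suitable transport noises prevent blow-up with high probability \cite{FL,Agr}.

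One reason to seek uniqueness for an inviscid equation is that it identifies the limit of vanishing viscosity. The works above deal with domains without boundary. In the presence of a no-slip wall, that limit is not understood even for smooth data in two dimensions: it is unknown whether the Navier--Stokes solutions converge to the solution $v$ of
\begin{equation}\label{Euler}
\partial_tv+v\cdot\nabla v+\nabla q=0,\qquad \div v=0,\qquad v\cdot n|_{\partial D}=0 .
\end{equation}
Convergence has been proved under symmetry assumptions, for data which are analytic, at least near the wall \cite{SC,Mae,KVW}, and for Gevrey perturbations of special shear flows \cite{GMM}. In Sobolev spaces the boundary layer can be strongly unstable \cite{Gre}. We refer to \cite{MM} for a survey. For general data one has equivalent conditions. Kato \cite{Kato} showed that convergence holds if and only if the dissipation in a layer of width $O(\nu)$ tends to zero. Variants involve tangential derivatives \cite{Wang}, the energy in the layer \cite{Kel} or the wall friction \cite{BT}, and a sufficient condition for uniformly bounded velocities is given in \cite{CEIV}. Vasseur and Yang \cite{VY} obtained an unconditional bound on the possible separation, which does not vanish with $\nu$.

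For stochastic equations with viscous term $\nu\Delta u$, the results known to us are also conditional. Kato's criterion was extended to additive noise by Luongo \cite{Luongo} and to noise of transport type by Goodair and Crisan \cite{GC}. The closest unconditional results change the viscous term. Masmoudi \cite{Mas} proved convergence when the viscosity in the directions parallel to a flat wall is much larger than in the normal direction, and Goodair \cite{Goo} recently treated such an anisotropic viscosity together with transport noise.

Our purpose is to obtain the inviscid limit from the noise alone. The heuristic picture is as follows. Small scale transport noise acts as an eddy viscosity \cite{Gal,FL}; see \cite{FGL} for a passive scalar near a boundary. At distance $\nu$ from the wall, the noise \eqref{noise} has diffusivity $\eps^2\nu^{2\alpha}$, and only in the tangential directions. One may therefore hope for Masmoudi's mechanism to operate when
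\begin{equation}\label{Lambda}
\Lambda:=\eps^2\nu^{2\alpha-1}\longrightarrow\infty .
\end{equation}
There are two obstacles. First, the eddy viscosity does not appear in the energy balance. To detect it one needs another functional, as in \cite{CM,JL}, and for that functional the nonlinearity does not cancel. Second, the energy inequality allows the velocity to concentrate on small parts of the layer, where the nonlinearity is much stronger than the noise. We overcome both obstacles in the whole range \eqref{Lambda}.

\subsection{Main results}

Let $H$ be the closure in $L^2(D;\R^d)$ of the divergence free fields in $C_c^\infty(D;\R^d)$, let $V=H\cap H^1_0$, and let $\Pi$ be the orthogonal projection onto $H$. We write $\<\cdot,\cdot\>$ and $\|\cdot\|$ for the scalar product and norm of $L^2(D)$, and $A_iu=\Pi(\sigma_i\cdot\nabla u)$. The time $T>0$ is arbitrary and fixed. We use the It\^o form of \eqref{SNS}.

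\begin{define}\label{def-sol}
A Leray solution of \eqref{SNS} with datum $u_0\in H$ consists of a filtered probability space satisfying the usual conditions, independent Brownian motions $(B^i)_i$ on it, and a progressively measurable process $u$ with the following properties. Its paths are weakly continuous in $H$ and belong to $L^2(0,T;V)$. Almost surely,
\begin{equation}\label{energy}
\|u_t\|^2+2\nu\int_0^t\|\nabla u_s\|^2\,\d s\le\|u_0\|^2\quad\text{for all }t\in[0,T].
\end{equation}
For every $\varphi\in V\cap C^\infty(\bar D)$, almost surely for all $t\in[0,T]$,
\begin{equation}\label{weak}
\aligned
\<u_t,\varphi\>={}&\<u_0,\varphi\>+\int_0^t\Big(\<u,u\cdot\nabla\varphi\>-\nu\<\nabla u,\nabla\varphi\>-\frac{\eps^2}2\sum_i\<A_iu,A_i\varphi\>\Big)\d s\\
&+\eps\sum_i\int_0^t\<u,\sigma_i\cdot\nabla\varphi\>\,\d B^i_s .
\endaligned
\end{equation}
\end{define}

Such solutions exist for all $u_0\in H$, by the usual Galerkin scheme; see Appendix \ref{app-exist}. Let $\mathcal T$ be the space of smooth fields $\varphi:[0,T]\times\bar D\to\R^d$ with $\div\varphi=0$ and $\varphi\cdot n=0$ on $\partial D$. These are the test fields of the inviscid problem, and they need not vanish on the wall. For $\varphi\in\mathcal T$, the defect of $u$ in the weak form of the stochastic Euler equations is
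\begin{equation}\label{R}
\aligned
R_t(\varphi)={}&\<u_t,\varphi_t\>-\<u_0,\varphi_0\>-\int_0^t\Big\<u,\partial_s\varphi+u\cdot\nabla\varphi+\frac{\eps^2}2\sum_iA_i^2\varphi\Big\>\d s\\
&-\eps\sum_i\int_0^t\<u,\sigma_i\cdot\nabla\varphi\>\,\d B^i_s .
\endaligned
\end{equation}
If $u$ is regular, then $R_t(\varphi)=-\int_0^t\!\int_{\partial D}\nu\,\partial_nu\cdot\varphi+O(\sqrt\nu)$. Hence $R$ is a weak expression for the wall friction.

In what follows $\nu\to0$ along a sequence and $\eps=\eps(\nu)$. For each $\nu$ we take an arbitrary Leray solution $u=u^\nu$, with datum $u_0^\nu$. Our first result needs no regularity of the data.

\begin{thm}\label{friction}
Let $d\in\{2,3\}$, $\alpha\in(0,1/2)$, $\eps\in(0,1]$ and $\sup_\nu\|u_0^\nu\|<\infty$. If \eqref{Lambda} holds, then
\begin{equation}\label{R-zero}
\lim_{\nu\to0}\E\sup_{t\in[0,T]}|R_t(\varphi)|=0\qquad\text{for every }\varphi\in\mathcal T .
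\end{equation}
\end{thm}

The main consequence is the inviscid limit.

\begin{thm}\label{limit}
Under the assumptions of Theorem \ref{friction}, let $v\in\mathcal T$ solve the Euler equations \eqref{Euler}, and let $u_0^\nu\to v_0$ in $H$. Then
\begin{equation}\label{conv}
\limsup_{\nu\to0}\E\bigg[\sup_{t\in[0,T]}\|u^\nu_t-v_t\|^2+\nu\int_0^T\|\nabla u^\nu_t\|^2\,\d t\bigg]\le C\limsup_{\nu\to0}\eps^2,
\end{equation}
where $C$ depends only on $D,T,\alpha,\chi$ and $v$. In particular, the left-hand side is zero if $\eps\to0$.
\end{thm}

\begin{rmk}
\begin{itemize}
\item[(a)] Condition \eqref{Lambda} allows $\eps=\nu^\gamma$ for every $0\le\gamma<\frac12-\alpha$. Thus any amplitude $\nu^\gamma$ with $0<\gamma<1/2$ enforces the inviscid limit if the noise is rough enough. It also follows that the iterated limit, first $\nu\to0$ and then $\eps\to0$, selects $v$. For $d=2$ and smooth $v_0$, the theorem applies on every finite time interval.
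\item[(b)] When $\eps\to0$, Kato's condition is part of the conclusion. The noise rules out anomalous dissipation here, in contrast with its effect in \cite{GLP,LT}.
\item[(c)] The restriction $\alpha<1/2$ is needed for \eqref{Lambda} to be compatible with $\eps\le1$. It is used again in Lemma \ref{lem-proj} and in the last step of Proposition \ref{prop-normal}.
\item[(d)] The proofs give no rate, and we do not claim that \eqref{Lambda} is necessary. They use that the noise is tangential and acts on the velocity. Isotropic noise, and noise acting on the vorticity as in \cite{CM,JL}, are not covered. The case $\eps=0$ remains open.
\end{itemize}
\end{rmk}

Our treatment of concentration also gives a criterion for the deterministic equations. It asks only for convergence in measure of one component of the velocity, without the $L^2$ smallness of \cite{Kel} or the uniform bounds of \cite{CEIV}. We write $\Gamma_r=\{x\in D:\rho(x)<r\}$.

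\begin{thm}\label{determ}
Let $\eps=0$, let $u^\nu$ be deterministic Leray solutions, let $v\in\mathcal T$ solve \eqref{Euler}, and let $u^\nu_0\to v_0$ in $H$. Then $\sup_{t\le T}\|u^\nu_t-v_t\|\to0$ if and only if, for all $a,b>0$,
\begin{equation}\label{measure}
\nu^{-1}\big|\{(t,x)\in[0,T]\times\Gamma_{a\nu}:|u^\nu\cdot n|>b\}\big|\longrightarrow0 .
\end{equation}
\end{thm}

Let us describe the proof. By Kato's argument, the friction is governed by the flux of tangential momentum carried by $u\cdot n$ across the layer. We cut the layer into cells of size comparable to $\nu$. In a cell where the velocity is $O(\Lambda)$, we apply It\^o's formula to a convex function of rapidly oscillating averages of $u$. The quadratic variation controls $u\cdot n$, and it beats the nonlinearity because $2\alpha<1$. In a cell where the velocity is much larger than $\Lambda$, the noise is negligible, and we switch to a thinner boundary corrector. The switch is spread over a logarithmically long range of amplitudes, which makes its cost small. The idea of adapting the scale to the local size of the solution appears, in a different form, in \cite{VY}.

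Section \ref{sec-prelim} contains preparations on the noise, the cells and the correctors. The two estimates just described are proved in Section \ref{sec-apriori}. Theorem \ref{friction} is proved in Section \ref{sec-friction}, and Theorems \ref{limit} and \ref{determ} in Section \ref{sec-limit}.

\section{Preliminaries}\label{sec-prelim}

Elements of $V$ are extended by zero outside $D$. The constant implied in $f\lesssim g$ may depend on $D,T,\alpha,\chi$, on $\sup_\nu\|u_0^\nu\|$ and on the test field $\varphi$, but never on $\nu$ or $\eps$. Further dependence is shown by subscripts or stated explicitly. We will often use \eqref{energy} and the inequality
\begin{equation}\label{Poincare}
\|u\|_{L^2(\Gamma_r)}\lesssim r\|\nabla u\|,\qquad u\in V,\ r\le z_0 .
\end{equation}
Since $J_j$ is antisymmetric, $J_j\nabla F$ is divergence free for every scalar function $F$. In particular $\div\tau_j=0$. Moreover $\tau_j\cdot\nabla\rho=0$, so that $\tau_j\cdot\nabla$ commutes with multiplication by functions of $\rho$. In $\Gamma_{z_0}$ we have $|n|=1$ and $\sum_j\tau_j\otimes\tau_j=I-n\otimes n$. Therefore
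\begin{equation}\label{trace}
(n\cdot\nabla u)\cdot n=-\sum_j(\tau_j\cdot\nabla u)\cdot\tau_j\quad\text{in }\Gamma_{z_0},\qquad u\in V .
\end{equation}

\subsection{Properties of the noise}

From \eqref{noise} and $|\sin(kz)|\le\min\{1,kz\}$ we get
\begin{equation}\label{upper}
\sum_k\|a_k\|_\infty^2<\infty,\qquad \sum_ka_k(z)^2\lesssim z^{2\alpha}.
\end{equation}
The roughness of the noise enters only through the following lower bound.

\begin{lem}\label{lem-rough}
Let $h\in C_c^\infty(0,1)$, $\ell>0$ and $m\ge0$, and suppose that $\chi=1$ on $[0,(m+1)\ell]$. Then for all $F\in L^1(D)$,
$$\Big|\int_Dh\Big(\frac\rho\ell-m\Big)F\,\d x\Big|^2\lesssim_h\ell^{-2\alpha}\sum_k\Big|\int_Da_k(\rho)F\,\d x\Big|^2 .$$
\end{lem}

\begin{proof}
Expand $h(z/\ell-m)=\sum_k\beta_k\sin(kz)$ on $[0,\pi]$. Parseval's identity gives $\sum\beta_k^2\lesssim_h\ell$ and $\sum k^2\beta_k^2\lesssim_h\ell^{-1}$. Hence $\sum k^{1+2\alpha}\beta_k^2\lesssim_h\ell^{-2\alpha}$ by H\"older's inequality. Multiplying the expansion by $\chi$, we find $h(z/\ell-m)=\sum_kk^{1/2+\alpha}\beta_ka_k(z)$, uniformly in $z\ge0$. It remains to apply the Cauchy--Schwarz inequality.
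\end{proof}

The operators $A_i$ are nonlocal. We need the following theorem \cite{Fro}: on a smooth bounded domain, the Helmholtz projection $\Pi$ is bounded on $L^2(D,w\,\d x)$ for every Muckenhoupt weight $w\in\mathrm A_2(\R^d)$. The weight $\mathrm{dist}(\cdot,\partial D)^{-2\alpha}$ belongs to this class because $2\alpha<1$.

\begin{lem}\label{lem-proj}
For $u\in V$ and $\varphi\in C^\infty(\bar D;\R^d)$,
\begin{align}
\sum_i\|\rho^{-\alpha}A_iu\|^2&\lesssim\|\nabla u\|^2,\label{weighted}\\
\sum_i\|A_i^2\varphi\|&\lesssim\max_j\big(\|\tau_j\cdot\nabla\varphi\|+\|(\tau_j\cdot\nabla)^2\varphi\|\big).\label{conormal}
\end{align}
\end{lem}

\begin{proof}
The first bound follows from the quoted theorem and \eqref{upper}. For the second, let $\tau=\tau_j$, and decompose a smooth field $f$ as $f=w+\nabla q$ with $w=\Pi f$. Both $\tau$ and $w$ are divergence free and tangent to $\partial D$. Thus for every smooth function $F$,
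$$\<\tau\cdot\nabla w,\nabla F\>=-\int_DD^2F(\tau,w)\,\d x=\<w\cdot\nabla\tau,\nabla F\> .$$
It follows that $(I-\Pi)(\tau\cdot\nabla w)=(I-\Pi)(w\cdot\nabla\tau)$. Next, $(\tau\cdot\nabla)\nabla q$ differs from the gradient $\nabla(\tau\cdot\nabla q)$ by a field bounded by $|\nabla\tau||\nabla q|$. Hence $\|\Pi(\tau\cdot\nabla w)\|\lesssim\|\tau\cdot\nabla f\|+\|\nabla q\|$. Altogether,
$$\|\tau\cdot\nabla\Pi f\|\lesssim\|\tau\cdot\nabla f\|+\|f\| .$$
With $f=a_k(\rho)\tau\cdot\nabla\varphi$ and $i=(k,j)$, this gives
$$\|A_i^2\varphi\|\lesssim\|a_k\|_\infty^2\big(\|(\tau\cdot\nabla)^2\varphi\|+\|\tau\cdot\nabla\varphi\|\big).$$
We sum over $i$ using \eqref{upper}.
\end{proof}

\subsection{Boundary cells}\label{sec-cells}

Fix $M\ge2$ and define
\begin{equation}\label{scales}
r_-=\nu/M,\qquad r_+=M\nu,\qquad L=M^3\nu,\qquad \lambda=1+\eps^2L^{2\alpha-1}.
\end{equation}
We always let $\nu\to0$ before varying any other parameter. So we may assume that $L$ is as small as needed, and in particular that $\chi=1$ on $[0,8L]$.

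Choose a maximal $L$-separated set $\{x_Q\}$ in $\partial D$. It has $O(L^{1-d})$ points. The cells are the balls $Q=B(x_Q,3L)$, and we put $Q^*=B(x_Q,8L)$. The overlap of the balls $Q^*$ is bounded by a dimensional constant. The balls $B(x_Q,2L)$ cover $\bar\Gamma_L$. Hence there are $\eta_Q\in C_c^\infty(Q)$ such that $\sum_Q\eta_Q=1$ on $\bar\Gamma_L$ and $|\nabla^k\eta_Q|\lesssim L^{-k}$ for $k=0,1,2$.

To $u\in V$ and a cell $Q$ we attach the nonnegative numbers $U_Q$, $P_Q$, $I_Q$ given by
\begin{gather*}
U_Q^2=L^{2-d}\|\nabla u\|^2_{L^2(Q^*)},\qquad
P_Q^2=L^{2-d-2\alpha}\sum_i\|A_iu\|^2_{L^2(Q^*\cap D)},\\
I_Q=L^{-d}\|u\cdot n\|^2_{L^2(Q)} .
\end{gather*}
Since $u$ vanishes on a ball of radius $L$ contained in $Q^*$, the Poincar\'e and Sobolev inequalities yield
\begin{equation}\label{local-P}
L^{-d/2}\|u\|_{L^2(Q^*)}+L^{-d/4}\|u\|_{L^4(Q^*)}\lesssim U_Q .
\end{equation}
For a family of processes $F=(F_Q)_Q$ we use the average
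$$\av{F}=\E\int_0^TL^{d-1}\sum_QF_Q(t)\,\d t .$$
We have $\rho\le8L$ on $Q^*$. Therefore \eqref{weighted}, the bounded overlap and \eqref{energy} show that every Leray solution satisfies
\begin{equation}\label{average}
\av{1}\lesssim1,\qquad \av{U^2+P^2}\lesssim L\,\E\int_0^T\|\nabla u\|^2\,\d t\lesssim M^3 .
\end{equation}

Let $O_Q$ be a rotation with $O_Qe_d=n(x_Q)$, and let $B_4^+=\{|y|<4,\ y_d>0\}$. A scalar function $g$ and a vector field $\psi$ on $B_4^+$ are carried to the cell by
$$g_Q(x_Q+LO_Qy)=g(y),\qquad \psi_Q(x_Q+LO_Qy)=O_Q\psi(y).$$
If $g$ and $\psi$ have compact support, then for small $L$ the functions $g_Q$ and $\psi_Q$ have compact support in $D\cap B(x_Q,4L)$. The next lemma is proved in Appendix \ref{app-compact}. Its first inequality involves only divergence free test fields, which do not see the pressure. This is possible because of the no-slip condition.

\begin{lem}\label{lem-compact}
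For every $\delta>0$ there are finitely many divergence free fields $\psi^l\in C_c^\infty(B_4^+;\R^d)$ and finitely many functions $g^l\in C_c^\infty(B_4^+)$ with the following property. For all sufficiently small $L$, all cells $Q$ and all $u\in V$,
\begin{align}
L^{-d/2}\|u\|_{L^2(Q)}&\le\delta U_Q+\Big(\sum_l\big|L^{-d}\<u,\psi^l_Q\>\big|^2\Big)^{1/2},\label{comp1}\\
I_Q^{1/2}&\le\delta U_Q+\Big(\sum_l\big|L^{1-d}\<(n\cdot\nabla u)\cdot n,g^l_Q\>\big|^2\Big)^{1/2}.\label{comp2}
\end{align}
\end{lem}

\subsection{Localizing Kato's corrector}

Let $\varphi\in\mathcal T$ be independent of time, and let $\zeta\in C_c^\infty([0,1))$ be equal to $1$ near $0$. Following \cite{Kato}, for $r\in\{r_-,r_+\}$ we define on $\bar D$
$$Z_Q^r=\div\big(\eta_Q\,\rho\,\zeta(\rho/r)\,(\varphi\otimes n-n\otimes\varphi)\big),$$
where the divergence acts on the second index. We also put
$$Z^r=\sum_QZ_Q^r,\qquad Z_Q=Z_Q^{r_+}-Z_Q^{r_-}.$$

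\begin{lem}\label{lem-corr}
These fields are divergence free and have the following properties.
\begin{itemize}
\item[(i)] $Z^r=\varphi$ on $\partial D$, $Z^r=0$ on $D\setminus\Gamma_r$, and
$$|Z^r|+|\tau_j\cdot\nabla Z^r|+|(\tau_j\cdot\nabla)^2Z^r|+r|\nabla Z^r|\lesssim1 .$$
\item[(ii)] $Z_Q\in C_c^\infty(D\cap Q)$ and $|Z_Q|+L|\nabla Z_Q|\lesssim_M1$.
\item[(iii)] For $u\in V$,
$$|\<u,u\cdot\nabla Z_Q^r\>|\lesssim\int_{Q\cap\Gamma_r}\big(r^{-1}|u\cdot n||u|+L^{-1}|u|^2\big)\,\d x .$$
\end{itemize}
\end{lem}

\begin{proof}
The divergence of an antisymmetric matrix field is divergence free. With $\zeta_1(s)=(s\zeta(s))'$ and $\varphi_\tau=\varphi-(\varphi\cdot n)n$, we have
$$Z_Q^r=\zeta_1(\rho/r)\,\eta_Q\varphi_\tau+\rho\,\zeta(\rho/r)\,\div\big(\eta_Q(\varphi\otimes n-n\otimes\varphi)\big).$$
The same formula with $\eta_Q$ replaced by $1$ gives $Z^r$, and (i) follows. Since $r\le L\le1$, differentiation shows that
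$$\nabla Z_Q^r=r^{-1}\zeta_1'(\rho/r)\,\eta_Q\,\varphi_\tau\otimes n+O(L^{-1})\,{\bf1}_{Q\cap\Gamma_r},$$
where $n$ carries the index of the derivative. This proves (iii) and the bound in (ii). Finally, $\zeta(\rho/r_+)-\zeta(\rho/r_-)$ vanishes near $\partial D$.
\end{proof}

\section{A priori estimates near the wall}\label{sec-apriori}

In this section $M$ is fixed and $u$ is a Leray solution. The stochastic integrals below are square integrable martingales, thanks to \eqref{energy} and \eqref{upper}.

\subsection{The equation in a cell}

For a divergence free field $\psi\in C_c^\infty(D\cap Q^*)$, we write
$$[\psi]=L^{1-\frac d2}\|\nabla\psi\|,\qquad[\psi]_\tau=L^{1-\frac d2}\max_j\|\tau_j\cdot\nabla\psi\|\lesssim[\psi].$$

\begin{lem}\label{lem-local}
We have
\begin{equation}\label{local-eq}
\d\big(L^{-d}\<u,\psi\>\big)=L^{-1}\big(\mathcal N(\psi)+\mathcal D(\psi)\big)\,\d t-\eps L^{-d}\sum_i\<\sigma_i\cdot\nabla u,\psi\>\,\d B^i,
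\end{equation}
where $\mathcal N(\psi)=L^{1-d}\<u,u\cdot\nabla\psi\>$ and $\mathcal D(\psi)$ is linear in $\psi$. Moreover,
\begin{align}
|\mathcal D(\psi)|&\lesssim U_Q[\psi]+\lambda P_Q[\psi]_\tau,\label{drift}\\
\eps^2L^{1-2d}\sum_i\<\sigma_i\cdot\nabla u,\psi\>^2&\lesssim\lambda U_Q^2\,L^{-d}\|\psi\|^2.\label{bracket}
\end{align}
\end{lem}

\begin{proof}
Equation \eqref{local-eq} is \eqref{weak}, with
$$\mathcal D(\psi)=-L^{1-d}\Big(\nu\<\nabla u,\nabla\psi\>+\frac{\eps^2}2\sum_i\<A_iu,\sigma_i\cdot\nabla\psi\>\Big).$$
The viscous part is at most $(\nu/L)U_Q[\psi]$. By \eqref{upper}, $\sum_ka_k(\rho)^2\lesssim L^{2\alpha}$ on $D\cap Q^*$. Hence the other part is bounded by a constant times
$$\eps^2L^{1-d}\cdot L^{\frac d2-1+\alpha}P_Q\cdot L^{\frac d2-1+\alpha}[\psi]_\tau=\eps^2L^{2\alpha-1}P_Q[\psi]_\tau .$$
Similarly, $\sum_i\|\sigma_i\cdot\nabla u\|^2_{L^2(Q^*)}\lesssim L^{2\alpha+d-2}U_Q^2$, which gives \eqref{bracket}.
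\end{proof}

\subsection{The normal velocity in cells of moderate amplitude}

The following proposition contains the regularizing effect of the noise.

\begin{prop}\label{prop-normal}
Assume \eqref{Lambda}. Then for all $M\ge2$ and $K\ge1$,
\begin{equation}\label{criterion}
\lim_{\nu\to0}\av{{\bf1}_{\{U\le K\lambda\}}\,I}=0 .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{Lambda}, we have $\lambda\to\infty$ and $\lambda\le2\eps^2L^{2\alpha-1}$ for small $\nu$. Fix $g\in C_c^\infty(B_4^+)$ and an index $j$. Write $\tau=\tau_j$, $J=J_j$ and $f=(\tau\cdot\nabla u)\cdot\tau$. It suffices to prove that
\begin{equation}\label{goal}
\lim_{\nu\to0}\av{{\bf1}_{\{U_Q\le K\lambda\}}\big|L^{1-d}\<f,g_Q\>\big|^2}=0 .
\end{equation}
Indeed, \eqref{trace}, \eqref{comp2} and \eqref{average} then show that the upper limit of the average in \eqref{criterion} is $O(\delta^2M^3)$ for every $\delta>0$.

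Let $N\ge1$ be an integer. In the rest of the proof, constants may depend on $M$ and $g$, but not on $N$ or $K$.

\medskip\noindent\textbf{Step 1: Oscillating test fields.}
Take $b\in C_c^\infty(0,1)$ such that $h=b'$ satisfies $\int h^2=1$. Let $\ell=L/N$. For integers $0\le m<4N$, put $b_m(z)=b(z/\ell-m)$, $h_m(z)=h(z/\ell-m)$ and
\begin{equation}\label{psi-m}
\psi_m=N^{\frac12}J\nabla\big(\ell\,b_m(\rho)g_Q\big)=N^{\frac12}\big(h_m(\rho)g_Q\tau+\ell\,b_m(\rho)J\nabla g_Q\big).
\end{equation}
These fields are divergence free and compactly supported in the disjoint slabs
$$S_m=\{x\in B(x_Q,4L):m\ell<\rho(x)<(m+1)\ell\}.$$
Since $\tau_{j'}\cdot\nabla\rho=0$ for every $j'$, they satisfy
$$|\psi_m|+L|\tau_{j'}\cdot\nabla\psi_m|+\ell|\nabla\psi_m|\lesssim N^{1/2}.$$
The normal segment joining a point of $S_m$ to the wall lies in $Q^*$. Integrating $\nabla u$ along these segments, we obtain
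\begin{equation}\label{slab}
|S_m|\lesssim\frac{L^d}N,\qquad\int_{S_m}|u|^2\,\d x\lesssim\ell L\|\nabla u\|^2_{L^2(Q^*)}=\frac{L^d}NU_Q^2 .
\end{equation}
For $\xi\in\R^{4N}$ let $\psi_\xi=\sum_m\xi_m\psi_m$. From the disjointness of the supports and \eqref{slab},
\begin{equation}\label{psi-xi}
\aligned
&L^{-\frac d2}\|\psi_\xi\|+[\psi_\xi]_\tau+N^{-1}[\psi_\xi]\lesssim|\xi|,\\
&|\mathcal N(\psi_\xi)|=L^{1-d}|\<u\cdot\nabla u,\psi_\xi\>|\le L^{-\frac d2}U_Q\big\||u|\,\psi_\xi\big\|\lesssim U_Q^2|\xi| .
\endaligned
\end{equation}
Define $X_Q=(L^{-d}\<u,\psi_m\>)_m\in\R^{4N}$. Integrating by parts in the first expression in \eqref{psi-m}, we find
$$|X_Q\cdot\xi|\lesssim L^{-d}N^{\frac12}\ell\,\|\nabla u\|_{L^2(Q^*)}(L^d/N)^{\frac12}|\xi|=U_Q|\xi|/N .$$
Thus, for a constant $C_0>0$,
\begin{equation}\label{X-bound}
|X_Q|\le C_0U_Q/N,\qquad |X_Q|^2\lesssim L^{-d}\|u\|^2_{L^2(Q^*)},
\end{equation}
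where the second bound comes from \eqref{psi-xi}.

\medskip\noindent\textbf{Step 2: Upper bound on the quadratic variation.}
By \eqref{local-eq}, the trace of the bracket of $X_Q$ is $L^{-1}q_Q\,\d t$, where
$$q_Q=\eps^2L^{1-2d}\sum_m\sum_i\<\sigma_i\cdot\nabla u,\psi_m\>^2 .$$
Put $\kappa=C_0K\lambda/N$ and $\Phi(x)=\kappa(\kappa^2+|x|^2)^{1/2}-\kappa^2$ for $x\in\R^{4N}$. This function is convex, and
$$0\le\Phi(x)\le|x|^2,\qquad|\nabla\Phi(x)|\le\min\{\kappa,|x|\},\qquad D^2\Phi(x)\ge2^{-3/2}\,\mathrm{Id}\ \text{ if }|x|\le\kappa .$$
By \eqref{X-bound}, $U_Q\le K\lambda$ implies $|X_Q|\le\kappa$. We apply It\^o's formula to $L^d\sum_Q\Phi(X_Q)$ and take expectations. With $\xi=\nabla\Phi(X_Q)$, this gives
$$\av{{\bf1}_{\{U\le K\lambda\}}\,q}\lesssim\E\,L^d\sum_Q|X_Q(T)|^2+\av{|\mathcal N(\psi_\xi)|+|\mathcal D(\psi_\xi)|}.$$
The first term on the right is $O(1)$, by \eqref{X-bound} and \eqref{energy}. We use $|\xi|\le\kappa$ for $\mathcal N$ and $|\xi|\le C_0U_Q/N$ for $\mathcal D$. Then \eqref{psi-xi} and \eqref{drift} yield
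$$|\mathcal N(\psi_\xi)|+|\mathcal D(\psi_\xi)|\lesssim\frac{K\lambda}NU_Q^2+U_Q^2+\frac\lambda NP_QU_Q .$$
In view of \eqref{average}, we arrive at
\begin{equation}\label{q-upper}
\av{{\bf1}_{\{U\le K\lambda\}}\,q}\lesssim1+\frac{K\lambda}N .
\end{equation}

\medskip\noindent\textbf{Step 3: Lower bound on the quadratic variation.}
Let $s_m=\<h_m(\rho)\,\tau\cdot\nabla u,\psi_m\>$. We apply Lemma \ref{lem-rough} with $F=(\tau\cdot\nabla u)\cdot\psi_m$ and sum over $m$:
\begin{equation}\label{s-m}
\sum_ms_m^2\lesssim\ell^{-2\alpha}\eps^{-2}L^{2d-1}q_Q\lesssim L^{2d-2}N^{2\alpha}\lambda^{-1}q_Q .
\end{equation}
Note that $\|\nabla u\|_{L^1(Q^*)}+L^{-1}\|u\|_{L^1(Q^*)}\lesssim L^{d-1}U_Q$ by \eqref{local-P}. Hence the second expression in \eqref{psi-m} gives
\begin{equation}\label{sum-s}
N^{-\frac12}\sum_ms_m=\Big\<\sum_mh_m(\rho)^2f,\,g_Q\Big\>+O(L^{d-1}U_Q/N).
\end{equation}
We now replace $\sum_mh_m^2$ by its mean value $1$. The function $c(z)=\int_0^z(\sum_mh_m^2-1)$ is $O(\ell)$ on $[0,4L]$. The field $E=\tau\cdot\nabla(g_Q\tau)$ satisfies $|E|+L|\nabla E|\lesssim L^{-1}$. We integrate by parts, first along $\tau$ and then along $n$, using $c'(\rho)=n\cdot\nabla(c(\rho))$:
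$$\<c'(\rho)f,g_Q\>=-\int_Dc'(\rho)\,u\cdot E\,\d x=\int_Dc(\rho)\,\div\big((u\cdot E)\,n\big)\,\d x=O(L^{d-1}U_Q/N).$$
We combine this with \eqref{sum-s}, the Cauchy--Schwarz inequality over the $4N$ values of $m$, and \eqref{s-m}. The result is
\begin{equation}\label{q-lower}
\big|L^{1-d}\<f,g_Q\>\big|^2\lesssim N^{2\alpha}\lambda^{-1}q_Q+N^{-2}U_Q^2 .
\end{equation}

\medskip\noindent\textbf{Step 4: Conclusion.}
By \eqref{q-lower}, \eqref{q-upper} and \eqref{average}, the average in \eqref{goal} is bounded by a constant times
$$N^{2\alpha}\lambda^{-1}+KN^{2\alpha-1}+N^{-2}.$$
Let first $\nu\to0$ and then $N\to\infty$. Since $2\alpha<1$, we obtain \eqref{goal}.
\end{proof}

\subsection{The momentum flux in cells of large amplitude}

This subsection is valid for all $\eps\in[0,1]$, without \eqref{Lambda}. Fix a time independent $\varphi\in\mathcal T$, a number $\delta>0$, and the fields $\psi^1,\psi^2,\dots$ of Lemma \ref{lem-compact}. We add the corrector to this finite family by setting $\psi_Q^0=Z_Q$, and we define the vector
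$$Y_Q=\big(L^{-d}\<u,\psi_Q^l\>\big)_{l\ge0}.$$
Let $\gamma:\R\to[0,1]$ be smooth, with $\gamma=0$ on $(-\infty,0]$ and $\gamma=1$ on $[1,\infty)$. For $K\ge3$, put
\begin{equation}\label{G}
G(s)=\gamma\Big(\frac{\log(s/(K\lambda))}{\log K}\Big),\qquad G(0)=0,\qquad G_Q=G(|Y_Q|).
\end{equation}
Thus $G(s)=0$ for $s\le K\lambda$, $G(s)=1$ for $s\ge K^2\lambda$, and
$$|sG'(s)|+|s^2G''(s)|\lesssim1/\log K .$$

\begin{prop}\label{prop-large}
We have
$$\limsup_{\nu\to0}\E\sup_{t\in[0,T]}\Big|\int_0^t\sum_QG_Q\<u,u\cdot\nabla Z_Q\>\,\d s\Big|\lesssim_{M,\delta}\frac1{\log K}.$$
\end{prop}

\begin{proof}
Here constants may depend on $M$ and $\delta$, but not on $K$. By Lemma \ref{lem-corr}(ii), $|\psi^l_Q|+L|\nabla\psi^l_Q|\lesssim1$ for all $l\ge0$. Hence \eqref{local-P} and \eqref{drift} give
$$|Y_Q|\lesssim U_Q,\qquad|\mathcal N(\psi_Q^l)|\lesssim U_Q^2,\qquad|\mathcal D(\psi_Q^l)|\lesssim U_Q+\lambda P_Q .$$
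By \eqref{bracket}, the bracket of $Y_Q$ is $O(L^{-1}\lambda U_Q^2)\,\d t$. The smooth function $F(y)=G(|y|)\,y^0$ satisfies
$$|\nabla F(y)-G(|y|)e_0|\lesssim\frac1{\log K},\qquad|\nabla F(y)|\lesssim{\bf1}_{\{|y|\ge K\lambda\}}\le\frac{|y|}{K\lambda},\qquad|D^2F(y)|\lesssim\frac1{K\lambda}.$$
Recall that $L^{d-1}\mathcal N(\psi^0_Q)=\<u,u\cdot\nabla Z_Q\>$. It\^o's formula and \eqref{local-eq} therefore give
\begin{equation}\label{Ito-F}
\aligned
\d\Big(L^d\sum_QF(Y_Q)\Big)={}&\sum_QG_Q\<u,u\cdot\nabla Z_Q\>\,\d t+L^{d-1}\sum_Q\mathcal E_Q\,\d t\\
&-\eps\sum_i\<\sigma_i\cdot\nabla u,\Xi\>\,\d B^i,
\endaligned
\end{equation}
where $\Xi=\sum_Q\sum_l\partial_lF(Y_Q)\,\psi_Q^l$ and
$$|\mathcal E_Q|\lesssim\frac{U_Q^2}{\log K}+\frac{U_Q}{K\lambda}(U_Q+\lambda P_Q)+\frac{\lambda U_Q^2}{K\lambda}.$$
These three terms come from the remaining part of $\mathcal N$, from $\mathcal D$ and from the bracket, respectively. As $\lambda\ge1$, \eqref{average} shows that $\av{|\mathcal E|}\lesssim1/\log K$.

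The other terms of \eqref{Ito-F} vanish in the limit. Indeed, at all times,
$$L^d\sum_Q|F(Y_Q)|\le\sum_Q|\<u,Z_Q\>|\lesssim\|u\|_{L^1(\Gamma_L)}\lesssim L^{1/2}.$$
The field $\Xi$ is bounded and supported in $\Gamma_{8L}$. By \eqref{upper} and \eqref{energy}, the quadratic variation of the martingale in \eqref{Ito-F} is thus at most a constant times
$$L^{2\alpha+1}\int_0^T\|\nabla u\|^2\,\d t\lesssim L^{2\alpha}.$$
Doob's inequality finishes the proof.
\end{proof}

\section{Vanishing of the wall friction}\label{sec-friction}

Theorem \ref{friction} follows from Proposition \ref{prop-normal} and the next statement.

\begin{prop}\label{prop-criterion}
Let $\eps\in[0,1]$ and $\sup_\nu\|u^\nu_0\|<\infty$. If \eqref{criterion} holds for all $M\ge2$ and $K\ge1$, then \eqref{R-zero} holds.
\end{prop}

We divide the proof into four steps.

\subsection*{Step 1: Reduction to time independent fields}

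By \eqref{R}, \eqref{energy}, \eqref{conormal} and Doob's inequality,
$$\E\sup_t|R_t(\varphi)|\le C\|\varphi\|_{C^1([0,T];C^2(\bar D))},$$
with $C$ independent of $\nu$ and $\varphi$. Every $\varphi\in\mathcal T$ is approximated in this norm by its Bernstein polynomials in $t$. These are finite sums of fields $\beta(t)\phi(x)$, with $\phi\in\mathcal T$ independent of time. For such a field, integration by parts gives
$$R_t(\beta\phi)=\beta(t)R_t(\phi)-\int_0^t\beta'(s)R_s(\phi)\,\d s .$$
We may therefore assume that $\varphi$ does not depend on time.

\subsection*{Step 2: The linear terms}

Fix $M\ge2$ and write $Z=Z^{r_+}$. By Lemma \ref{lem-corr}(i), $\varphi-Z\in V$, so \eqref{weak} applies to it. Since $\<A_iu,A_i\phi\>=-\<u,A_i^2\phi\>$ for smooth $\phi$, we get
$$|R_t(\varphi-Z)|=\Big|\nu\int_0^t\<\nabla u,\nabla(\varphi-Z)\>\,\d s\Big|\lesssim(\nu/r_+)^{1/2}=M^{-1/2}.$$
The field $Z$ and its tangential derivatives in Lemma \ref{lem-corr}(i) have $L^2$ norm $O(r_+^{1/2})$. By \eqref{conormal} and Doob's inequality, all terms of $R_t(Z)$ except the nonlinear one are $O(r_+^{1/2})$ in the norm $\E\sup_t|\cdot|$. Consequently,
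\begin{equation}\label{R-red}
\E\sup_t|R_t(\varphi)|\lesssim M^{-1/2}+r_+^{1/2}+\E\sup_t\Big|\int_0^t\<u,u\cdot\nabla Z\>\,\d s\Big| .
\end{equation}

\subsection*{Step 3: The nonlinear term}

Fix $\delta\in(0,1)$ and $K\ge3$, and let $G_Q$ be as in \eqref{G}. We split
$$\aligned
\<u,u\cdot\nabla Z\>={}&\sum_QG_Q\<u,u\cdot\nabla Z_Q\>+\sum_QG_Q\<u,u\cdot\nabla Z^{r_-}_Q\>\\
&+\sum_Q(1-G_Q)\<u,u\cdot\nabla Z_Q^{r_+}\>\\
=:{}&T_1+T_2+T_3 .
\endaligned$$
The term $T_1$ is the subject of Proposition \ref{prop-large}. For the other two we use Lemma \ref{lem-corr}(iii), the bounded overlap and \eqref{Poincare}. Since $r_-=r_+^2/L=\nu/M$, we obtain
$$|T_2|\lesssim r_-^{-1}\|u\|^2_{L^2(\Gamma_{r_-})}\lesssim\frac\nu M\|\nabla u\|^2,$$
$$|T_3|\lesssim\Big(L^d\sum_Q(1-G_Q)I_Q\Big)^{1/2}\|\nabla u\|+\frac\nu M\|\nabla u\|^2,$$
with constants independent of $M$, $\delta$ and $K$. By \eqref{energy} and the Cauchy--Schwarz inequality,
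\begin{equation}\label{T23}
\E\int_0^T(|T_2|+|T_3|)\,\d t\lesssim M^{-1}+M^{3/2}\av{(1-G_Q)I_Q}^{1/2}.
\end{equation}
If $G_Q<1$, then $|Y_Q|\le K^2\lambda$, and \eqref{comp1} gives $I_Q^{1/2}\le\delta U_Q+K^2\lambda$. If in addition $U_Q>K^2\lambda/\delta$, then $I_Q\le4\delta^2U_Q^2$. In all cases, therefore,
$$(1-G_Q)I_Q\le4\delta^2U_Q^2+{\bf1}_{\{U_Q\le K^2\lambda/\delta\}}\,I_Q .$$
We use \eqref{average}, and the hypothesis \eqref{criterion} with $K^2/\delta$ in place of $K$, to get
\begin{equation}\label{good}
\limsup_{\nu\to0}\av{(1-G_Q)I_Q}\lesssim\delta^2M^3 .
\end{equation}

\subsection*{Step 4: Conclusion}

Collecting \eqref{R-red}, \eqref{T23}, \eqref{good} and Proposition \ref{prop-large}, we have
$$\limsup_{\nu\to0}\E\sup_t|R_t(\varphi)|\le C\big(M^{-1/2}+M^3\delta\big)+\frac{C_{M,\delta}}{\log K},$$
where $C$ is independent of $M$, $\delta$ and $K$. We let $K\to\infty$, then $\delta\to0$, and finally $M\to\infty$. This proves Proposition \ref{prop-criterion}, and hence Theorem \ref{friction}. \qed

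\section{The inviscid limit}\label{sec-limit}

\begin{proof}[Proof of Theorem \ref{limit}]
We use only \eqref{R-zero} and the energy inequality. Let $w=u-v$. Since $v$ solves \eqref{Euler}, we have $\|v_t\|=\|v_0\|$ and
$$\<u,\partial_tv+u\cdot\nabla v\>=\<u,w\cdot\nabla v\>=\<w,w\cdot\nabla v\> .$$
Moreover, $\<u,\sigma_i\cdot\nabla v\>=\<w,\sigma_i\cdot\nabla v\>$. We expand $\|w_t\|^2=\|u_t\|^2+\|v_t\|^2-2\<u_t,v_t\>$, and insert \eqref{energy} and \eqref{R} with $\varphi=v$:
$$\aligned
\|w_t\|^2+2\nu\int_0^t\|\nabla u\|^2\,\d s\le{}&\|w_0\|^2-2\int_0^t\<w,w\cdot\nabla v\>\,\d s-\eps^2\int_0^t\sum_i\<u,A_i^2v\>\,\d s\\
&-2\eps\sum_i\int_0^t\<w,\sigma_i\cdot\nabla v\>\,\d B^i_s-2R_t(v).
\endaligned$$
The third term on the right is $O(\eps^2)$ by \eqref{conormal}. By the Burkholder--Davis--Gundy inequality and \eqref{upper}, the expected supremum of the martingale over $[0,t]$ is at most
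$$C\eps\,\E\Big(\int_0^t\|w\|^2\,\d s\Big)^{1/2}\le C\eps^2+C\,\E\int_0^t\|w\|^2\,\d s .$$
Gr\"onwall's lemma now yields
$$\E\Big[\sup_{t\le T}\|w_t\|^2+\nu\int_0^T\|\nabla u\|^2\,\d t\Big]\le C\Big(\|w_0\|^2+\eps^2+\E\sup_{t\le T}|R_t(v)|\Big).$$
The last term tends to zero by Theorem \ref{friction}, and \eqref{conv} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{determ}]
Here $\lambda=1$. Assume \eqref{measure}, and fix $M$, $K$ and $b>0$. Let
$$\mu_Q=L^{-d}\big|\{x\in Q\cap D:|u\cdot n|>b\}\big| .$$
Since $Q\cap D\subset\Gamma_{3M^3\nu}$ and the cells have bounded overlap, \eqref{measure} implies $\av{\mu}\to0$. H\"older's inequality and \eqref{local-P} give $I_Q\lesssim b^2+\mu_Q^{1/2}U_Q^2$. Hence
$$\av{{\bf1}_{\{U\le K\}}\,I}\lesssim b^2+K^2\av{\mu}^{1/2}.$$
As $b$ is arbitrary, \eqref{criterion} holds. Proposition \ref{prop-criterion} gives \eqref{R-zero}, and the previous proof with $\eps=0$ gives the convergence to $v$.

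Conversely, suppose that $\sup_t\|u^\nu_t-v_t\|\to0$. Then
$$2\nu\int_0^T\|\nabla u^\nu\|^2\,\d t\le\|u^\nu_0\|^2-\|u^\nu_T\|^2\longrightarrow0 .$$
By Chebyshev's inequality and \eqref{Poincare}, the quantity in \eqref{measure} is at most a constant times $a^2b^{-2}\nu\int_0^T\|\nabla u^\nu\|^2\,\d t$, so it tends to zero.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem-compact}}\label{app-compact}

Let $B_r$ be the ball of radius $r$ centred at the origin. For $\kappa\in(0,1]$, let $\mathcal W_\kappa$ be the set of divergence free fields $w\in H^1(B_4;\R^d)$ which vanish on $\{y_d<-\kappa\}$. We claim that, given $\delta>0$, there are $\kappa$ and finite families $\psi^l$, $g^l$ as in the lemma such that all $w\in\mathcal W_\kappa$ satisfy
\begin{align}
\|w\|_{L^2(B_3)}&\le\frac\delta2\|\nabla w\|_{L^2(B_4)}+\Big(\sum_l\Big|\int w\cdot\psi^l\,\d y\Big|^2\Big)^{1/2},\label{flat1}\\
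\|w_d\|_{L^2(B_3)}&\le\frac\delta2\|\nabla w\|_{L^2(B_4)}+\Big(\sum_l\Big|\int\partial_dw_d\,g^l\,\d y\Big|^2\Big)^{1/2}.\label{flat2}
\end{align}

Suppose that \eqref{flat1} fails for every choice. Take a sequence $(\phi^l)_l$ which is $L^2$-dense among the divergence free fields in $C_c^\infty(B_4^+;\R^d)$. The failure for $\kappa=1/k$ and the family $k\phi^1,\dots,k\phi^k$ provides $w^k\in\mathcal W_{1/k}$ with
$$\|w^k\|_{L^2(B_3)}=1,\qquad\|\nabla w^k\|_{L^2(B_4)}\le\frac2\delta,\qquad\Big|\int w^k\cdot\phi^l\,\d y\Big|\le\frac1k\quad(l\le k).$$
By the Poincar\'e inequality and Rellich's theorem, a subsequence converges weakly in $H^1(B_4)$ and strongly in $L^2(B_4)$. The limit $w$ is divergence free, vanishes on $\{y_d<0\}$, and has $\|w\|_{L^2(B_3)}=1$. It is orthogonal to $J_j\nabla F$ for all $j$ and all $F\in C_c^\infty(B_4^+)$. Hence its curl vanishes in $B_4^+$. Since $w\in H^1(B_4)$, its curl vanishes in all of $B_4$. So $w$ is harmonic in $B_4$ and zero on an open set. Thus $w=0$, a contradiction.

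For \eqref{flat2} we argue in the same way, using an $L^2$-dense sequence in $C_c^\infty(B_4^+)$ and the normalization $\|w^k_d\|_{L^2(B_3)}=1$. The limit satisfies $\partial_dw_d=0$ in $B_4$ and vanishes on $\{y_d<0\}$. Hence $w_d=0$, which is again a contradiction. Taking the smaller of the two values of $\kappa$ proves the claim.

Now let $u\in V$ and $w(y)=O_Q^Tu(x_Q+LO_Qy)$. Uniformly in $Q$ and $y\in B_4$,
$$\rho(x_Q+LO_Qy)=Ly_d+O(L^2),\qquad n(x_Q+LO_Qy)=O_Qe_d+O(L).$$
For small $L$ we therefore have $w\in\mathcal W_\kappa$. Moreover $\|\nabla w\|_{L^2(B_4)}\le U_Q$. After a change of variables, \eqref{flat1} gives \eqref{comp1}. Likewise \eqref{flat2} gives \eqref{comp2}, with $\delta/2$ in place of $\delta$ and with the constant vector $O_Qe_d$ in place of $n$. Replacing this vector by $n$ changes both sides by at most $C_\delta LU_Q$, by \eqref{local-P}. This error is less than $\delta U_Q/4$ for small $L$. \qed

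\section{Existence of Leray solutions}\label{app-exist}

The proofs above apply to every Leray solution and do not use this appendix. We recall the classical construction \cite{FG}, in order to point out that it needs no smoothness of the noise beyond \eqref{upper}. Let $\Pi_m$ be the projection onto the first $m$ Stokes eigenfunctions, and solve
$$\d u^m=\Pi_m(\nu\Delta u^m-u^m\cdot\nabla u^m)\,\d t-\eps\sum_i\Pi_m(\sigma_i\cdot\nabla u^m)\circ\d B^i,\qquad u^m_0=\Pi_mu_0 .$$
The operators $\Pi_m(\sigma_i\cdot\nabla)\Pi_m$ are skew-symmetric. Hence the solution is global and satisfies the energy equality pathwise. Tested against a fixed eigenfunction $e$, with $m$ large, the It\^o correction is
$$-\frac{\eps^2}2\sum_i\<\sigma_i\cdot\nabla u^m,\Pi_m(\sigma_i\cdot\nabla e)\>,$$
and its term of index $i=(k,j)$ is $O(\|a_k\|_\infty^2\|\nabla u^m\|\|\nabla e\|)$. Thus $\<u^m,e\>$ has drift bounded in $L^2(0,T)$ and bounded diffusion coefficient, uniformly in $m$. Together with the energy bound, this gives tightness in $L^2(0,T;H)$ and in the space of weakly continuous $H$-valued paths.

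One then passes to the limit through the Skorohod representation, as in \cite{FG}. The correction converges because $\Pi_m(\sigma_i\cdot\nabla e)\to A_ie$ strongly, $\nabla u^m$ converges weakly, and the series is dominated thanks to \eqref{upper}. Inequality \eqref{energy} follows by lower semicontinuity, and \eqref{weak} extends from eigenfunctions to $V$ by density.

\begin{thebibliography}{99}\small

\bibitem{Agr} A. Agresti, On the absence of blow-up in the 3D Navier--Stokes equations with transport noise. arXiv:2607.15140.

\bibitem{BG} M. Bagnara, L. Galeati, Refined uniqueness results for 2D Euler and gSQG with rough Kraichnan noise. arXiv:2601.05982.

\bibitem{BGM} M. Bagnara, L. Galeati, M. Maurelli, Regularization by rough Kraichnan noise for the generalised SQG equations. \emph{Math. Ann.} (2025).

\bibitem{BT} C. Bardos, E. S. Titi, Mathematics and turbulence: where do we stand? \emph{J. Turbul.} 14 (2013).

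\bibitem{CM} M. Coghi, M. Maurelli, Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity. arXiv:2308.03216.

\bibitem{CEIV} P. Constantin, T. Elgindi, M. Ignatova, V. Vicol, Remarks on the inviscid limit for the Navier--Stokes equations for uniformly bounded velocity fields. \emph{SIAM J. Math. Anal.} 49 (2017).

\bibitem{FGL} F. Flandoli, L. Galeati, D. Luo, Eddy heat exchange at the boundary under white noise turbulence. \emph{Philos. Trans. Roy. Soc. A} 380 (2022).

\bibitem{FG} F. Flandoli, D. Gatarek, Martingale and stationary solutions for stochastic Navier--Stokes equations. \emph{Probab. Theory Related Fields} 102 (1995).

\bibitem{FL} F. Flandoli, D. Luo, High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations. \emph{Probab. Theory Related Fields} 180 (2021).

\bibitem{Fro} A. Fr\"ohlich, The Helmholtz decomposition of weighted $L^q$-spaces for Muckenhoupt weights. \emph{Ann. Univ. Ferrara Sez. VII} 46 (2000).

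\bibitem{Gal} L. Galeati, On the convergence of stochastic transport equations to a deterministic parabolic one. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8 (2020).

\bibitem{GLP} L. Galeati, E. Luongo, U. Pappalettera, Anomalous properties of 2D active scalars perturbed by rough transport noise. arXiv:2609.25897.

\bibitem{GMM} D. G\'erard-Varet, Y. Maekawa, N. Masmoudi, Gevrey stability of Prandtl expansions for 2-dimensional Navier--Stokes flows. \emph{Duke Math. J.} 167 (2018).

\bibitem{Goo} D. Goodair, Anisotropic inviscid limit for the Navier--Stokes equations with transport noise between two plates. arXiv:2603.13199.

\bibitem{GC} D. Goodair, D. Crisan, The zero viscosity limit of stochastic Navier--Stokes flows. arXiv preprint (2023).

\bibitem{Gre} E. Grenier, On the nonlinear instability of Euler and Prandtl equations. \emph{Comm. Pure Appl. Math.} 53 (2000).

\bibitem{JL} S. Jiao, D. Luo, Well-posedness of stochastic mSQG equations with Kraichnan noise and $L^p$ data. arXiv preprint (2024).

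\bibitem{Kato} T. Kato, Remarks on zero viscosity limit for nonstationary Navier--Stokes flows with boundary. In: \emph{Seminar on Nonlinear Partial Differential Equations}, Springer, 1984.

\bibitem{Kel} J. P. Kelliher, On Kato's conditions for vanishing viscosity. \emph{Indiana Univ. Math. J.} 56 (2007).

\bibitem{Kra} R. H. Kraichnan, Small-scale structure of a scalar field convected by turbulence. \emph{Phys. Fluids} 11 (1968).

\bibitem{KVW} I. Kukavica, V. Vicol, F. Wang, The inviscid limit for the Navier--Stokes equations with data analytic only near the boundary. \emph{Arch. Ration. Mech. Anal.} 237 (2020).

\bibitem{LT} D. Luo, B. Tang, Anomalous regularity and scaling limit by rough transport noise for stochastic 2D fluid models on the torus. arXiv:2611.12003.

\bibitem{Luongo} E. Luongo, Inviscid limit for stochastic Navier--Stokes equations under general initial conditions. \emph{J. Differential Equations} 389 (2024).

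\bibitem{Mae} Y. Maekawa, On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane. \emph{Comm. Pure Appl. Math.} 67 (2014).

\bibitem{MM} Y. Maekawa, A. Mazzucato, The inviscid limit and boundary layers for Navier--Stokes flows. In: \emph{Handbook of Mathematical Analysis in Mechanics of Viscous Fluids}, Springer, 2018.

\bibitem{Mas} N. Masmoudi, The Euler limit of the Navier--Stokes equations, and rotating fluids with boundary. \emph{Arch. Ration. Mech. Anal.} 142 (1998).

\bibitem{SC} M. Sammartino, R. E. Caflisch, Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space, I and II. \emph{Comm. Math. Phys.} 192 (1998).

\bibitem{VY} A. F. Vasseur, J. Yang, Boundary vorticity estimates for Navier--Stokes and application to the inviscid limit. \emph{SIAM J. Math. Anal.} 55 (2023).

\bibitem{Wang} X. Wang, A Kato type theorem on zero viscosity limit of Navier--Stokes flows. \emph{Indiana Univ. Math. J.} 50 (2001).

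\end{thebibliography}

\end{document}
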